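\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Outer billiards outside regular polygons with many sides: open sets without periodic points and interval exchanges of every type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large $N$, the outer billiard outside the regular $N$-gon has an open set free of periodic points. Hence periodic points are dense, or of full measure, for only finitely many regular polygons. More generally, every interval exchange, after an arbitrarily small change of its lengths, occurs as a return map on a parallelogram for all sufficiently large $N$. The proof uses no computer calculations.
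\end{abstract}

\section{Introduction}

Let $\gamma$ be a convex polygon, called the table. From a point $p$ outside $\gamma$, draw the support line that has $\gamma$ on its right. If this line meets $\gamma$ in a single vertex $a$, put $Tp=2a-p$.

\begin{Def}
The map $T$ is the \emph{outer billiard} outside $\gamma$. A point $p$ is a \emph{boundary} point if $T^np$ is undefined for some $n\in\Z$. Any other point is \emph{periodic} if its orbit is finite, and \emph{aperiodic} if its orbit is infinite.
\end{Def}

Boundary points lie on countably many lines, and periodic points form an open set.

Outer billiards go back to B.~Neumann, and J.~Moser \cite{Moser} proposed them as a model problem on stability. For regular polygons all orbits are bounded \cite{VS,Kol,GS}, and attention has turned to the \emph{periodicity problems} (see \cite{R12}):
\begin{enumerate}
\item Does the regular $N$-gon have an aperiodic point?
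\item Do its periodic points have full measure? Are they at least dense?
\end{enumerate}

For $N=3,4,6$ there are no aperiodic points. S.~Tabachnikov \cite{Tab} proved that for $N=5$ they exist and have measure zero. Ph.~Rukhovich \cite{R12,Rtame} obtained the same answer for $N=8,10,12$, with a computer-assisted proof for the dodecagon; see also \cite{BC}. All these proofs rest on self-similarity.

The first problem was settled by A.~Belyi, A.~Kanel-Belov, Ph.~Rukhovich and V.~Timorin \cite{BKRT}: aperiodic points exist for all $N\ne3,4,6$. The second has remained open outside the seven cases above. A conjecture attributed to R.~Schwartz says that almost every orbit is periodic for every $N$; see \cite{HEdge}, which also reports extensive experiments.

Interval exchanges enter the subject in two ways. Outer billiards outside trapezoids reduce to one-dimensional maps \cite{Genin}. Embeddings of interval exchanges in planar piecewise isometries, along invariant curves, are studied in \cite{AGPR,PR}, where the isometries are not restricted to a prescribed countable family.

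From now on $\gamma$ is a regular $N$-gon centred at $0$. Put $\Phi=-T$ for even $N$ and $\Phi=T^2$ for odd $N$. In both cases $\Phi$ is a piecewise translation with the same periodic points as $T$.

\begin{Def}
Let $\sigma$ be a permutation of $\{1,\dots,d\}$ and $\lambda\in\R_{>0}^d$. The \emph{exchange} $(\sigma,\lambda)$ is the map $f$ that cuts an interval $I$ into open intervals $I_1,\dots,I_d$ of lengths $\lambda_1,\dots,\lambda_d$ and rearranges them in the order $I_{\sigma(1)},\dots,I_{\sigma(d)}$. A map of the plane \emph{contains} this exchange if, in suitable affine coordinates, a positive power of the map is defined on each $I_i\times(0,1)$ and equals $(x,y)\mapsto(f(x),y)$ there. The power may depend on $i$.
\end{Def}

Our main results are the following theorems.

\begin{Th}\label{T1}
There is $N_0$ such that, for every $N\ge N_0$, some open parallelogram outside the regular $N$-gon contains no periodic point of the outer billiard.
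\end{Th}

\begin{Th}\label{T2}
For every $N\ge N_0$ the periodic points do not have full measure. Moreover, the set of aperiodic points has positive lower density in the plane.
\end{Th}

\begin{Th}\label{T3}
Let $d\ge2$, let $\sigma$ be a permutation of $\{1,\dots,d\}$, and let $\Lambda\subset\R_{>0}^d$ be a nonempty open cone. For every sufficiently large $N$, the map $\Phi$ contains an exchange $(\sigma,\lambda)$ such that $\lambda\in\Lambda$ and $\lambda_1,\dots,\lambda_d$ are linearly independent over $\Q$.
\end{Th}

For irreducible $\sigma$ these exchanges are minimal, by Keane's theorem \cite{Keane}. We do not estimate $N_0$, and the proof says nothing about small cases such as $N=7$.

The proof has three parts. Sections~\ref{S2}--\ref{S4} find inside the outer billiard a family of systems with arbitrarily many parameters, called ladders. For a given $N$ we can prescribe these parameters approximately and impose one exact linear relation between angles. Sections~\ref{S5} and~\ref{S6} construct a ladder with an exchange that survives every small perturbation preserving one such relation. The reason it survives is that each uncontrolled displacement is met twice, with a half-turn in between. Section~\ref{S7} makes the arithmetic choices.

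\section{Basic notation and remarks}\label{S2}

We identify the plane with $\C$. Put $M=N/2$ for even $N$ and $M=N$ for odd $N$, and let
\[
\theta=\pi/M,\qquad \zeta=e^{i\theta},\qquad \mu=2-2\cos\theta .
\]

We recall the form of $\Phi$ far from the table (cf.\ \cite{VS,Kol,GS}). For even $N$, take the vertices to be $a_n=-\zeta^n/2$ and put $c_n=0$. For odd $N$, rotate and scale $\gamma$ so that its longest diagonals, taken with both orientations, are $a_nb_n$ with $b_n-a_n=\zeta^n/2$. Let $c_n$ be the common end of the diagonals $n$ and $n+1$. It is alternately the initial and the terminal end, so $c_n-c_{n-1}=\pm\zeta^n/2$.

Let $r_n$ be the ray from $c_n-\zeta^n/2$ in the direction $-i\zeta^{n+1/2}$. Far from the table,
\begin{equation}\label{far}
\Phi(p)=p+\zeta^n\quad\text{between } r_{n-1}\text{ and }r_n .
\end{equation}
Indeed, for even $N$ the support vertex there is $a_n$, and $\Phi(p)=p-2a_n$. For odd $N$ the two successive support vertices are $a_n,b_n$, and $\Phi(p)=p+2(b_n-a_n)$. The ray $r_n$ lies on the line of the side $a_na_{n+1}$ or, when $a_n=a_{n+1}$, on the image of the line $b_nb_{n+1}$ under the half-turn about $a_n$.

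\begin{Def}
A \emph{sawtooth orbit} is a sequence $X_n\in\R\setminus\Z$, $n\in\Z$, with
\[
X_{n+1}-2X_n+X_{n-1}=-\mu\bigl(\{X_n\}-\tfrac12\bigr).
\]
Its \emph{state} at time $n$ is the pair $(\{X_n\},\,X_{n+1}-X_n)$.
\end{Def}

This is the sawtooth standard map \cite{Ash}. Its relation to regular polygons was explored by G.~Hughes \cite{HDf}. We need the following form of it.

\begin{Lm}\label{lift}
Let $(X_n)$ be a sawtooth orbit with $|X_{n+1}-X_n|\le C$. Let $\kappa\in\Z+N/2$ be large in terms of $C$ and $N$. Put
\[
Y_n=\frac{\kappa-(X_n-X_{n-1})}{\mu},\qquad p_n=c_n+Y_{n+1}\zeta^n-Y_n\zeta^{n+1}.
\]
Then $p_n$ is obtained from $p_{n-1}$ by $\kappa+O(1)$ steps \eqref{far}, and their number is determined by $\kappa$, $n$ and $\lfloor X_n\rfloor-\lfloor X_{n-1}\rfloor$. The point $p_n$ is an invertible affine function of the state at time $n$, and this function depends only on $\kappa$ and $n\bmod 2M$.
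\end{Lm}

\begin{proof}
We have $Y_{n+1}-Y_n=\{X_n\}-\frac12$, which gives the last assertion. It also gives
\[
\Re\bigl((p_n-c_n)\zeta^{-n-1/2}\bigr)=\bigl(\{X_n\}-\tfrac12\bigr)\cos(\theta/2).
\]
So $p_n$ lies strictly between $r_n$ and $r_n+\zeta^n$, far from the table. Further,
\[
(p_n-c_n)-(p_{n-1}-c_{n-1})=(Y_{n+1}-2\cos\theta\,Y_n+Y_{n-1})\zeta^n
=(\kappa-\lfloor X_n\rfloor+\lfloor X_{n-1}\rfloor)\zeta^n .
\]
Thus $p_n-p_{n-1}$ is a positive integer multiple of $\zeta^n$, and the points $p_{n-1},p_{n-1}+\zeta^n,\dots,p_n-\zeta^n$ all lie between $r_{n-1}$ and $r_n$.
\end{proof}

\section{Reduction to a sector}\label{S3}

Let $t,\psi$ be real numbers, with $\psi>0$ small. Put
\[
s=2\sin(\psi/2),\qquad S_\varphi(z)=e^{i\varphi}(z-i)-i .
\]
The map $S_\varphi$ is the rotation by $\varphi$ about $\cot(\varphi/2)$.

\begin{Def}
A \emph{$(t,\psi)$-orbit} is a sequence $(z_j)_{j\in\Z}$ in the sector $|\arg z|<\psi/2$, together with angles $\varphi_j\in t+\psi\Z$ such that $z_{j+1}=S_{\varphi_j}(z_j)$. It is \emph{central} if $\psi$, all $|z_j-1|$ and all $|\varphi_j-\pi/2|$ are less than $1/100$.
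\end{Def}

The next lemma shows that a single polygon carries the $(t,\psi)$-orbits for many pairs $(t,\psi)$. This is what allows us to treat all large $N$, whatever their divisors.

\begin{Lm}\label{chart}
Let $t=a\theta$ and $\psi=q\theta$ with coprime integers $a,q$. Given a central $(t,\psi)$-orbit, put $n_0=0$ and $n_{j+1}=n_j+\varphi_j/\theta$. There is a sawtooth orbit with the following properties.
\begin{enumerate}
\item Its increments are bounded in terms of $a,q,M$.
\item Its state at time $n_j$ is an invertible real-affine function of $z_j$, and this function depends only on $a,q,M$.
\item The integers $\lfloor X_n\rfloor$, $0\le n\le n_j$, are determined by $\varphi_0,\dots,\varphi_{j-1}$.
\end{enumerate}
\end{Lm}

\begin{proof}
We construct a broken line that moves with a real time $x$. Put $\alpha_j=n_j\theta-\psi/2$. Let $d_l(x)=e^{iy}$, where $y\in[-\psi/2,\psi/2)$ and $y\equiv x-\alpha_l\pmod\psi$. The vector $d_l$ rotates with unit speed, and it jumps by $-is$ at the times $n\theta$ with $n\equiv la\pmod q$. Define vertices $w_l(x)$ by $w_{l-1}-w_l=d_l$ and
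\[
w_j(x)=-\tfrac i2(z_j-i)e^{i(x-\alpha_j)}\qquad(\alpha_j\le x\le\alpha_{j+1}).
\]
This is consistent at $x=\alpha_{j+1}$, where $w_j=-\frac i2(z_{j+1}+i)$ and $d_{j+1}=1$. Let $u_l=(w_{l-1}+w_l)/2$. Since $a$ and $q$ are coprime, at every time $n\theta$ we have
\[
\Re(u_l-u_{l+q})=\sum_{r=0}^{q-1}\cos(r\theta-\psi/2)=\tfrac s2\cot(\theta/2)=:W .
\]

We claim that \emph{if $d_l$ jumps at a time $x\in[\alpha_j,\alpha_{j+1}]$, then $\Re u_l(x)$ is positive for $l\le j$ and negative for $l>j$.} For $l\ne j,j+1$ this follows from $|\Re(u_l-w_j)|\ge\frac32\cos(\psi/2)>|w_j|$. On $[\alpha_j,\alpha_{j+1}]$ the function $\Re w_j$ increases, since $\arg w_j$ runs from about $-3\pi/4$ to about $-\pi/4$. At the first jump of $d_j$ in this interval, $\Re u_j=\frac12\Im(z_je^{i\psi/2})>0$. At the last jump of $d_{j+1}$, $\Re u_{j+1}=\frac12\Im(z_{j+1}e^{-i\psi/2})<0$. As $\Re d_l=\cos(\psi/2)$ at every jump of $d_l$, the claim follows.

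Choose $b>0$ with $ab\equiv1\pmod q$, and put $X_n=\Re u_{bn}(n\theta)/W$. Fix $n$ with $n\theta\in[\alpha_j,\alpha_{j+1}]$ and write $l=bn$. By the claim, $X_n\notin\Z$ and $\lfloor X_n\rfloor=\max\{k: l+kq\le j\}$. This gives property 3. It also shows that $u_l$ jumps by $-is(\lfloor X_n\rfloor+\frac12)$ at time $n\theta$. Between multiples of $\theta$ the point $u_l$ rotates about $0$, and $\Re u_l$ is continuous. Hence
\[
\Re u_l((n+1)\theta)-2\cos\theta\,\Re u_l(n\theta)+\Re u_l((n-1)\theta)
=s\sin\theta\,\bigl(\lfloor X_n\rfloor+\tfrac12\bigr).
\]
Next, $\Re d_{l+r}((n+1)\theta)=\Re d_{l-r}((n-1)\theta)$ for all $r$, and this number does not depend on $n$. Therefore the first and third terms above equal $WX_{n+1}+E$ and $WX_{n-1}-E$ for a constant $E$. Since $s\sin\theta/W=\mu$, the sequence $(X_n)$ is a sawtooth orbit.

Finally, $W(X_{n+1}-X_n)=\Re((\zeta-1)u_l(n\theta))-E$, and here $l$ may be replaced by any index congruent to it modulo $q$. Taking $|l-j|\le q$ gives property 1. For $n=n_j$ we may take $l=j$. Then $W\{X_n\}=\Re u_j$ and $u_j=-\frac i2(z_j-i)e^{i\psi/2}+\frac12e^{-i\psi/2}$, which gives property 2.
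\end{proof}

\section{Return maps and ladders}\label{S4}

\begin{Def}
A \emph{ladder} is given by angles $\tau_1,\dots,\tau_L\in(\pi/2,\pi)$ and real numbers $F_1,\dots,F_L$. Let $g_j$ be the rotation by $\tau_j$ about $F_j$. The ladder map acts on pairs (point, \emph{level}) by
\[
(\xi,j)\mapsto\bigl(g_j\xi,\ j-\sgn\Im g_j\xi\bigr).
\]
It is undefined if $g_j\xi$ is real or the new level is not in $\{1,\dots,L\}$.
\end{Def}

Adding a common constant to the $F_j$, or multiplying them by a positive number, gives a conjugate map.

Ladders describe the returns of $(t,\psi)$-orbits to the sides of the sector when $t$ is near $\pi/2$. (For the sawtooth map, angles near $\pi/2$ were studied in \cite{LV}.) Write $t=\pi/2+c\psi$ and $t_j=t+j\psi$. Given positive integers $K_j\equiv1\pmod4$, put
\begin{equation}\label{par}
\tau_j=\frac\pi2+\bigl(K_j(c+j)-1\bigr)\psi,\qquad
F_j=\cot\frac{t_j}2\Bigl(\cos\frac\psi2+\sin\frac\psi2\cot\frac{\tau_j}2\Bigr)+js .
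\end{equation}
Note that $\tau_j\equiv K_jt_j-\psi\pmod{2\pi}$.

\begin{Lm}\label{passage}
Fix $L$ and compact intervals in $(0,\infty)$ and in $(\pi/2,\pi)$, to contain $c$ and the $\tau_j$ respectively. There is $\eta>0$ such that the following holds for small $\psi$. Every bi-infinite orbit of the ladder \eqref{par} whose states satisfy $|\xi-F_j|<\eta\psi^2$ gives a central $(t,\psi)$-orbit. A state $(\xi,j)$ contributes $K_j$ consecutive points, the first of which is $S_{t_j}((\xi-js)e^{-i\psi/2})$. The angles used depend only on the sequence of levels.
\end{Lm}

\begin{proof}
Consider a state $(\xi,j)$. Write $K=K_j$, $\tau=\tau_j$, $O=\cot(t_j/2)$, $\xi'=g_j\xi$, and put $y_k=S_{t_j}^k((\xi-js)e^{-i\psi/2})$.

Suppose first that $\xi=F_j$. Then
\[
y_k=O+\rho e^{i(kt_j-(\tau+\psi)/2)},\qquad \rho=O\,\frac{\sin(\psi/2)}{\sin(\tau/2)},
\]
and $y_{K-k}=\overline{y_k}$. The signed distance from $y_k$ to the upper side of the sector is
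\[
\rho\bigl(\sin(\tau/2)-\sin(\chi_k-\tau/2)\bigr),\qquad \chi_k=k\pi/2+(k(c+j)-1)\psi .
\]
It is positive exactly when $\chi_k\notin[\tau,\pi]$ modulo $2\pi$. For $0<k<K$ we have $0<(k(c+j)-1)\psi<\tau-\pi/2-\psi$, and the middle expression exceeds $\psi$ when $k\ge2$. Going through the four residues of $k$ modulo $4$, we see that $\chi_k$ is at distance at least $\psi$ from $[\tau,\pi]$. Together with the symmetry, this shows that $y_1,\dots,y_{K-1}$ lie in the sector, at distance more than $\eta\psi^2$ from its sides, for a suitable $\eta$.

For a general $\xi$ with $|\xi-F_j|<\eta\psi^2$ these points therefore still lie in the sector, and $y_K=(\xi'-js)e^{i\psi/2}$. We now use the identity $se^{i\psi/2}=-i(e^{i\psi}-1)$.

If $\Im\xi'<0$, then $y_K$ lies in the sector, and we take it as the last point. The point
\[
S_{t_j}(y_K)=S_{t_{j+1}}\bigl((\xi'-(j+1)s)e^{-i\psi/2}\bigr)
\]
is the first point for the state $(\xi',j+1)$.

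If $\Im\xi'>0$, we take as the last point
\[
S_{t_{j-1}}(y_{K-1})=(\xi'-(j-1)s)e^{-i\psi/2}.
\]
It lies in the sector, and its image under $S_{t_{j-1}}$ is the first point for $(\xi',j-1)$.
\end{proof}

It is convenient to fold all levels of a ladder into one plane. Let $D_0$ be complex conjugation, and put $D_j=g_jD_{j-1}$ and $h_j=-\Im D_j$. The affine functions $h_0,\dots,h_L$ have unit gradients, and the gradient turns by $\tau_j$ from $h_{j-1}$ to $h_j$. We call the cooriented lines $h_j=0$ the \emph{lines} of the ladder. Conversely, up to congruence, any sequence of cooriented lines with such turning angles comes from a ladder: $F_{j+1}-F_j$ is the signed length cut out on line $j$ by its two neighbours. Let $R_j$ be the reflection with $h_j\circ R_j=-h_{j-1}$.

\begin{Lm}\label{fold}
The ladder map describes the following motion of a point $z$. A point moving up at level $j$ passes to level $j+1$ if $h_j(z)>0$; if $h_j(z)<0$, it is replaced by $R_jz$, which moves down at level $j-1$. A point moving down at level $j$ passes to level $j-1$ if $h_{j-1}(z)>0$; if $h_{j-1}(z)<0$, it is replaced by $R_jz$, which moves up at level $j+1$.
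\end{Lm}

\begin{proof}
Put $\xi=D_{j-1}z$ for a point moving up and $\xi=\overline{D_jz}$ for a point moving down. Then $g_j\xi$ equals $D_jz$ and $\overline{D_{j-1}z}$ respectively. It remains to note that $D_{j-1}R_jz=\overline{D_jz}$.
\end{proof}

The sequence of levels visited by a point is its \emph{route}. Routes can be run backwards. The mirrors of $R_j$ and $R_{j+1}$ make the angle $(\tau_j+\tau_{j+1})/2$. Summing over the steps, we see that the product of reflections along a closed route with $m_j$ visits to level $j$ has rotation angle
\begin{equation}\label{angle}
\pm\sum_j m_j\tau_j .
\end{equation}

\section{Switches}\label{S5}

Fix an irrational multiple $\tau^\circ$ of $\pi$ that is slightly larger than $\pi/2$. The three numerical examples in this section are written for the angle $\pi/2$, and $\tau^\circ$ is taken so close to $\pi/2$ that their strict inequalities persist.

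\begin{Def}
The \emph{gate} $(o,\nu)$, where $o\in\C$ and $\nu\in\C^*$, has the coordinate $w=(z-o)/\nu$, the reflection $w\mapsto-\bar w$, and three open sectors:
\[
\text{\emph{safe}: }|\arg w|<\tfrac{\pi-\tau^\circ}2,\qquad
\text{\emph{peak}: }|\arg w+\tfrac\pi2|<\tfrac{\tau^\circ}2,\qquad
\text{\emph{valley}: }|\arg w-\tfrac\pi2|<\tfrac{\tau^\circ}2 .
\]
A \emph{stack} is a finite list of gates, ordered from bottom to top. A point in the safe sector passes a gate in either direction. A point moving up in the peak sector, or moving down in the valley sector, is reflected and reverses its direction. A stack \emph{carries} $z$ by an isometry $g$ if $z$, entering at the bottom, leaves at the top after reflections with product $g$.
\end{Def}

By Lemma~\ref{fold}, a gate acts as the two consecutive ladder lines $\Re(we^{i\tau^\circ/2})=0$ and $\Re(we^{-i\tau^\circ/2})=0$. For now the directions of different gates are unrelated.

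\begin{Lm}\label{connector}
Let $S,S'$ be finite sets and $\beta\in\C$, and suppose that a line strictly separates $S\cup(S+\beta)$ from $S'$. There is a stack that carries all points of $S$ along one route by $z\mapsto z+\beta$, and such that $S'$ is safe for all its gates. By slightly translating two of the gates, one can change $\beta$ by any small vector.
\end{Lm}

\begin{proof}
Let $\mathcal H\subset\C^*\times S^1$ be the set of pairs $(g(a)/a,\,g')$, where $a\ne0$, $g'$ is the linear part of $g$, and some stack with $0$ safe for all its gates carries $a$ by $g$. Applying a similarity centred at $0$, we can prescribe $a$. Putting one stack on another then shows that $\mathcal H$ is a semigroup.

Take the lower gate $(1,-1)$ and the upper gate $(-1,1)$. The point $0$ is safe for both. The point $-2-2i$ passes the lower gate, is reflected by the upper one to $-2i$, is reflected by the lower one to $2-2i$, and passes the upper one. Every orientation-preserving isometry close to this translation is a product of reflections in two nearby mirrors. So $\mathcal H$ contains a neighbourhood of $(i,1)$ and, taking fourth powers, a neighbourhood of the identity. The group $\C^*\times S^1$ is connected, so it equals $\mathcal H$.

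Next take the lower gate $(-4-7i,\,2+i)$ and the upper gate $(-10+10i,\,1)$. The point $0$ has lower coordinate $3+2i$, which is safe. It lies on the line $\ell$ between the safe and peak sectors of the upper gate; for the angle $\tau^\circ$, shift that gate slightly to keep this true. The upper reflection takes $0$ to $-20$, whose lower coordinate $-5+6i$ is in the valley sector. The lower reflection takes $-20$ to $10i$, which is safe for the upper gate. Thus, near $0$, this stack lets the points on one side of $\ell$ pass, and it carries those on the other side by an isometry $Z_1$ with $Z_1(0)\ne0$.

Reflect this stack in the perpendicular to $\ell$ at $0$, which interchanges peak and valley sectors, and reverse the order of the gates. Running routes backwards, we get a second stack and an isometry $Z_2$ with $Z_2^{-1}(0)\ne0$. The second stack lets pass the points near $0$ on the first side of $\ell$. It carries by $Z_2$ every point whose image is near $0$ on the other side.

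Between these two stacks insert one that carries $Z_1(0)$ by $Z_2^{-1}Z_1^{-1}$, with $0$ safe. Since $\mathcal H$ is the whole group, the inserted stack exists, and it may be taken to begin with two gates whose mirrors are not parallel and are used once each. Small translations of these two gates turn the total isometry from the identity into any small translation. Finally, after a similarity we may assume that the separating line is $\ell$, that $S$ is on the reflected side, and that $S$, $S'$ and $\beta$ are as close to $0$ as we need.
\end{proof}

\begin{Def}
A \emph{move} of a finite set $X$ of labelled points translates a subset $S$ by a vector $\beta$, possibly zero, where some line strictly separates $S\cup(S+\beta)$ from $X\setminus S$.
\end{Def}

The inverse of a move is a move. We regard sets up to translation. Then moving $S$ by $\beta$ is the same as moving $X\setminus S$ by $-\beta$, which is also a move.

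\begin{Lm}\label{switch}
For every move there are a stack, called a \emph{switch}, and an isometry $g$ with the following properties. The stack carries $X\setminus S$ along one route by $g$, and it carries $S$ along another route by $z\mapsto g(z+\beta)$. At each gate the two routes have equally many peak reflections and equally many valley reflections. By slightly translating two gates, one can change $\beta$ by any small vector.
\end{Lm}

\begin{proof}
Put $S'=X\setminus S$. Some line strictly separates $S\cup(S+\beta/2)$ from $S'\cup(S'-\beta/2)$. After a similarity, this is the line through $0$ and $2+2i$, the set $S'$ is on the same side as the point $2$, and $X$ and $\beta$ are close to $0$.

Take the bottom gate $(i,-i)$ and the top gate $(1+2i,1)$, and let $P$ be the reflection of the top gate. The point $0$ passes the bottom gate, is reflected by the top one to $2$, is reflected by the bottom one to $2+2i$, and passes the top one. The product of the two reflections is the half-turn $\iota$ about $1+i$, which interchanges the sides of the line.

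Between these gates insert the stack of Lemma~\ref{connector} that translates $S\cup\iota S'$ by $\beta/2$ and for which the sets $S'$, $\iota(S+\beta/2)$ and $P(S'\cup(S+\beta/2))$ are safe. Each point of $X$ ascends the inserted stack twice and is translated once: a point of $S$ on the first ascent, a point of $S'$ on the second. The two isometries are $g(z)=\iota z+\beta/2$ on $S'$ and $\iota(z+\beta/2)=g(z+\beta)$ on $S$.
\end{proof}

Peak and valley reflections alternate along a route. Hence \emph{the two routes of a switch have the same linear part after any perturbation of its lines.}

We shall apply moves to the ends of finitely many oriented segments. A move is \emph{neutral} if $S$ contains both ends or neither end of each segment. A set of segments is \emph{spread} if their projections on some line are pairwise disjoint. It is \emph{separable} if it is a single segment, or if a line missing all the segments divides it into two nonempty separable sets. A tuple of $k\ge2$ vectors is \emph{admissible} if they are nonzero and do not all have the same direction.

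\begin{Lm}\label{segments}
\begin{enumerate}
\item Neutral moves take a separable set of segments to any spread set of segments with the same vectors.
\item Suppose that $k$ segments of a spread set have an admissible tuple of vectors. This tuple can be changed to any admissible tuple with the same sum, the result being spread and the other vectors unchanged. Besides neutral moves, one needs only moves for which $S$ contains the head of one of the $k$ segments, the tail of another, and both ends or neither end of every remaining segment.
\end{enumerate}
\end{Lm}

\begin{proof}
1. In a spread set, every small displacement of the segments is a product of neutral moves, with lines passing between consecutive segments. Any two spread sets with the same vectors are joined by a path of spread sets: dilate the sets of midpoints by a large factor, and join them through sets of widely separated points. So all spread sets are equivalent.

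Now let a line divide a separable set into separable sets $Y,Y'$. By induction, each of them can be brought by neutral moves to a position with disjoint horizontal projections. First move $Y'$ far from $Y$, in a direction that is neither vertical nor parallel to any line used in these two sequences. Then carry out both sequences, each time moving the side that does not contain the other set. The result is spread.

2. Suppose two vectors $v,v'$ of the tuple have different directions, and choose a linear form $f$ with $f(v)>0>f(v')$. By part 1 we may centre these two segments on the line $f=0$ and keep all others off it. Moving the points with $f>0$ by a small $\beta$ replaces $v,v'$ by $v+\beta,v'-\beta$. The relation of having different directions defines a connected graph on the tuple, so we reach all nearby tuples with the same sum.

It remains to see that the admissible tuples with a given sum form a connected set. For $k=2$ this set is the complement of a segment or a point in a plane. For $k\ge3$ its complement lies in finitely many affine subspaces of codimension at least two.
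\end{proof}

\section{A ladder with a persistent exchange}\label{S6}

\begin{Lm}\label{main}
Let $\sigma$ and $\Lambda$ be as in Theorem~\ref{T3}. There exist a ladder $\mathcal L$ with all angles equal to some $\tau$ and with centres $F_1^0,\dots,F_L^0$, positive integers $m_1,\dots,m_L$ with sum $m$, and real functions $\lambda_i(\tau_1,\dots,\tau_L;F_1,\dots,F_L)$, $1\le i\le d$, such that:
\begin{enumerate}
\item[(a)] $m_L=1$, $m$ is even, $\sum jm_j$ is odd, and $m\tau$ is an odd multiple of $\pi$.
\item[(b)] Each $\lambda_i$ is a linear form in the differences $F_{j+1}-F_j$. Its coefficients are Laurent polynomials in the $e^{i\tau_j/2}$ over $\Q(i)$. At the angles of $\mathcal L$ the $d$ forms are linearly independent, and $\lambda(\mathcal L)\in\Lambda$.
\item[(c)] Every ladder close to $\mathcal L$ with $\sum m_j\tau_j=m\tau$ contains, at one of its levels, the exchange $(\sigma,\lambda)$. Each of the $d$ pieces follows a single route, and all states involved satisfy $|\xi-F_j|<C$ for a constant $C$.
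\end{enumerate}
\end{Lm}

\begin{proof}
We first build an ideal system consisting of a stack with $n=10d-12$ ladder lines above it. In the last step we approximate it by a ladder.

\medskip\noindent\emph{Step 1. Windows.}
Choose affine functions $H_1,\dots,H_n$, with unit gradients turning successively by $\tau^\circ$, and points $q_1,\dots,q_n$, so that
\[
H_k(q_k)=0,\qquad H_l(q_k)>0\ \ (l<k),\qquad q_{k-1}=P_kq_k .
\]
Here $P_k$ is the reflection with $H_k\circ P_k=-H_{k-1}$. To do this, go down from $k=n$, each time taking the constant term of $H_{k-1}$ large.

Choose isometries $C_k$ with $C_k(0)=q_k$, $C_{k-1}=P_kC_k$ and $H_k(C_kw)=(-1)^k\Im w$. \emph{Window} $k$ is a small neighbourhood of $q_k$ with the coordinate $w$. Since $H_{k+1}(q_k)=-H_k(q_{k+1})<0$, Lemma~\ref{fold} gives the following rule.

\begin{quote}
$(*)$ A point that ascends through an even window $k$ with coordinate $w$ comes back down through window $k+\sgn\Im w$ with the same coordinate. (For $k=n$ we use only $\Im w<0$.)
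\end{quote}

Thus an even window cuts a set along the real axis, and an odd window glues two sets along it. For $2\le k\le n$, let $\Omega_k$ be the open set of points that ascend, are reflected once by $P_k$, and leave these $n$ lines downwards. It is nonempty, as it contains the points near $q_k$ with $H_k<0$.

\medskip\noindent\emph{Step 2. Passes.}
The stack will send certain descending points back up. We call such a descent and ascent a \emph{trip}. All trips will have the same linear part, a reflection $R$.

Assign to window $k$ a list of $n/2-1$ indices: for each $l\equiv k\pmod2$ with $3\le l\le n$, take $l$ if $l>k$ and $l-1$ if $l\le k$. A \emph{pass} from an odd window $k$ to an even window $k'$ consists of $n-1$ trips. They are separated by reflections $P_l$ in the sets $\Omega_l$, first for the list of $k$ and then for the list of $k'$. The trip between the two lists is the \emph{middle} trip.

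Using the same letters for isometries and their linear parts, put
\[
Q_k=\Bigl(\prod_{l\text{ in the list of }k}P_lR\Bigr)C_k .
\]
Rotations commute and $C_{k+2}=P_{k+2}P_{k+1}C_k$, so $Q_{k+2}=Q_k$. Therefore all passes have the same linear part $Q_2^{-1}RQ_1$ in the window coordinates. This argument does not use the equality of the angles between the lines.

Turning the axis of $R$ by $\chi$ changes the angle of the rotation $Q_2^{-1}RQ_1$ by $\pm2(n-1)\chi$. Fix $R$ so that
\begin{equation}\label{half}
Q_2^{-1}RQ_1=-1 .
\end{equation}
Let $\nu$ be a unit normal to the axis of $R$, and put $e=Q_2^{-1}\nu$. By \eqref{half}, $Q_1e=Q_2e$. Since $P_{l+1}P_l$ is the rotation by $2\tau^\circ$, this says that $P_2$ turns the vector $C_2e$ by $(n-2)\tau^\circ$. So $C_2e$ makes the angle $(n-1)\tau^\circ/2$ with the line $H_2=0$. This angle is not a multiple of $\pi$, hence $e$ is not real. Choose the sign of $\nu$ so that $\Im e>0$.

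\medskip\noindent\emph{Step 3. Links.}
Represent an interval $J$ in a window by the parallelogram $\{xe+y: x\in J,\ |y|<\rho\}$, with a fixed small $\rho>0$. We perform the exchange by $d-1$ cuts and $d-1$ gluings.

For $1\le i<d$, cut number $i$ receives $I_i\cup\dots\cup I_d$ in window $10i-8$, with the right end of $I_i$ at $0$. By $(*)$, $I_i$ leaves through window $10i-9$ and the rest through window $10i-7$. Gluing number $i$ receives $I_{\sigma(1)},\dots,I_{\sigma(i)}$, already joined, in window $10i-2$ with right end at $0$. It also receives $I_{\sigma(i+1)}$ in window $10i-4$ with left end at $0$. Their union leaves through window $10i-3$. The result of the last gluing goes to the first cut.

Each outgoing piece must be taken to the window where it is next needed. This gives $3(d-1)$ \emph{links}. In the window coordinates a link must be a translation by $xe$, where $x$ is as follows:
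\[
\begin{array}{ll}
\text{from cut $i$ to cut $i+1$:}& x=-\lambda_{i+1};\\
\text{for $I_k$, from a cut to a gluing:}& x=0\text{ or }x=\pm\lambda_k;\\
\text{from gluing $i$ to gluing $i+1$:}& x=-\lambda_{\sigma(i+1)};\\
\text{from the last gluing to the first cut:}& x=\sum_k\lambda_k-\lambda_{\sigma(d)}-\lambda_1 .
\end{array}
\]
Number the links by $b=1,\dots,3(d-1)$. Then link $b$ must be the translation by
\begin{equation}\label{need}
\Bigl(\sum_i\epsilon_{bi}\lambda_i\Bigr)e
\end{equation}
for certain $\epsilon_{bi}\in\{0,\pm1\}$. Each window is an end of at most one link, and the two ends of a link differ by at least $3$.

Let $k_1,k_1',\dots,k_p,k_p'$ be the consecutive integers, increasing or decreasing, from the initial window of link $b$ to its final window. The $k_r$ are odd, the $k'_r$ are even, and $p\ge2$. The link will consist of $2p$ passes. Passes $2r-1$ and $2r$ both go from $k_r$ to $k'_r$, and we call them a \emph{couple}. In the ideal system pass $r$ will take the coordinate $w_{r-1}$ to $w_r$, where
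\[
w_0=w_{2p}=0,\qquad w_r=\delta\bigl(b\pm(-1)^rb^2i\bigr)\quad(0<r<2p).
\]
Here $\delta>0$ is small, and the sign is plus for an increasing link and minus for a decreasing one. By $(*)$, each pass of the link is then followed by the next.

\medskip\noindent\emph{Step 4. The ends of the trips.}
Each pass has $2(n-1)$ ends of trips. Join the corresponding ends for the two passes of a couple by a segment, with its head at the odd-numbered pass. The first and last segments of a couple are prescribed by the $w_r$. Place the others by working from both sides towards the middle trip, subject to two conditions. The two segments of a non-middle trip have vectors related by $R$. The two segments adjacent to a reflection $P_l$ lie in $\Omega_l$ and are related by $P_l$. For small $\delta$ these new segments can be put near distinct points, different from all $q_k$.

The set of all segments is separable. It suffices to check this inside one window, which contains at most one segment from each link. In the coordinate $w/\delta$ these are vertical segments $[b-b^2i,\,b+b^2i]$, except for at most one segment from $0$ to $b_0\pm b_0^2i$. The vertical segments with $b>b_0$ are split off by vertical lines. Those with $b<b_0$ lie strictly on one side of the line of the exceptional segment, since $b^2<bb_0$.

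For a given link, the initial segments of the middle trips have vectors $Q_1(w_{2r-2}-w_{2r-1})$, $1\le r\le p$. By \eqref{half}, their final segments have vectors $RQ_1(w_{2r}-w_{2r-1})$. Both tuples are admissible. Since $w_0=w_{2p}$, their sums are related by $R$.

Let $f$ be a nonzero linear form with $f\circ R=f$. By Lemma~\ref{segments} we can change the two tuples into $(v_r)$ and $(Rv_r)$, where $(v_r)$ is admissible and $f(v_1)>0>f(v_2)$. Do this for every link. Now the two segments of every trip have vectors related by $R$. So neutral moves lead to any spread position that is \emph{symmetric}, meaning that the two ends of each trip are mirror images in the axis of $R$.

For $i=1,\dots,d$ in turn, go to a symmetric spread position in which the line $f=0$ meets only the following segments. For each link with $\epsilon_{bi}=-1$, it crosses the middle segments with vectors $v_1$ and $Rv_1$. For each link with $\epsilon_{bi}=1$, it crosses those with vectors $v_2$ and $Rv_2$. In this position make the move with $S=\{f>0\}$ and $\beta=0$, and call it the $i$-th \emph{special} move. Apart from whole segments, $S$ contains both ends of one middle trip from each of these links. That trip belongs to a pass with number $r$ such that $(-1)^r=\epsilon_{bi}$.

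Reverse the whole sequence of moves and realize it by switches placed one above another (Lemma~\ref{switch}). The resulting stack carries an isometric copy of a symmetric position to the original position of the ends. Below it put one more gate, whose mirror is the axis of that copy and whose valley sector contains the copy. Every initial end of a trip now descends, is reflected by the bottom gate, and ascends to the corresponding final end. The linear part of each trip is $R$. This completes the ideal system.

\medskip\noindent\emph{Step 5. Cancellation.}
Perturb all lines of the ideal system slightly, and let the $C_k$ vary continuously with them. Rule $(*)$ remains true. The passes are defined by finitely many strict inequalities, so each pass keeps its route on a fixed neighbourhood of its initial point.

The two routes of each switch still have equal linear parts. Therefore the ascent through the switches along the route of an end $x$ is a map
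\[
z\mapsto G(z+\beta(x)),\qquad \beta(x)=\sum_{\text{switches $\omega$ that move }x}\beta_\omega ,
\]
where the isometry $G$ and the vectors $\beta_\omega$ depend only on the lines. If $R_1$ is the reflection of the bottom gate, the trip from $x$ to $x'$ is
\[
z\mapsto G\bigl(R_1(G^{-1}z-\beta(x))+\beta(x')\bigr).
\]
So all trips still have a common linear part $R=GR_1G^{-1}$, and all passes have the linear part $Q_2^{-1}RQ_1$.

\emph{Assume that the perturbation preserves \eqref{half}.} Then pass $r$ of a link is a map $w\mapsto a_r-w$, and the link is the translation by $\sum_r(-1)^ra_r$. Each $a_r$ is the sum of a term depending only on the two windows and of one term, linear in $\beta_\omega$, for each end of a trip moved by a switch $\omega$. We go through these terms.

\begin{itemize}
\item The terms depending only on the windows cancel within each couple.
\item If a switch moves both ends of a segment, it adds equal terms to the two passes of a couple. These cancel.
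\item A switch from Lemma~\ref{segments}(2) also moves two further points. They are both initial ends, or both final ends, of middle trips of an odd and an even pass of one link. The resulting terms are both $-Q_2^{-1}RG\beta_\omega$ or both $Q_2^{-1}G\beta_\omega$, whatever the windows. These cancel too.
\item The $i$-th special switch $\omega$ also moves both ends of a middle trip in each link with $\epsilon_{bi}\ne0$. This adds $Q_2^{-1}(1-R)G\beta_\omega$ to the corresponding $a_r$. The vector is a real multiple of the perturbed $e=Q_2^{-1}\nu$, and we \emph{define} $\lambda_i$ by writing it as $\lambda_ie$.
\end{itemize}

Hence link $b$ is exactly the translation \eqref{need}. In the ideal system $\lambda=0$. If the perturbation is small and all $\lambda_i>0$, the pieces of Step 3 stay in the neighbourhoods where the passes keep their routes. They therefore undergo the exchange $(\sigma,\lambda)$.

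By the last assertion of Lemma~\ref{switch}, translations of gates change $\lambda_1,\dots,\lambda_d$ independently. Translations do not affect \eqref{half}. We use them to make $\lambda$ a small vector in $\Lambda$.

\medskip\noindent\emph{Step 6. Passing to a ladder.}
Call a cooriented line \emph{idle} if its positive side contains a fixed large disc that contains all points considered so far. Inserting idle lines between gates does not affect the motion. The multiples of $\tau^\circ$ are dense modulo $2\pi$. So, after turning each gate by an arbitrarily small angle, we can insert idle lines so that the gradients turn by exactly $\tau^\circ$ throughout the part above the bottom gate.

Now insert $l$ idle lines just above the bottom gate, and let the common turning angle $\tau$ vary in $[\tau^\circ,\tau^\circ+4\pi/l]$. Keep the apexes of the gates and the direction of $H_n$ fixed. For large $l$ the other gates and the lines $H_k$ barely move, while the bottom gate makes at least two full turns. In the ideal system the angle of $Q_2^{-1}RQ_1$ is strictly monotone in the direction of the bottom gate. By the intermediate value theorem, there is $\tau$ for which \eqref{half} holds and the bottom gate is close to its ideal position. This is the ladder $\mathcal L$.

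Consider the closed route formed by the reflection $P_2$ and a pass from window $1$ to window $2$, with any choice of routes in the switches. Let $m_j$ be its number of visits to level $j$. It visits all levels, and the top one only once. By \eqref{angle}, relation \eqref{half} says that $\sum m_j\tau_j$ is an odd multiple of $\pi$. Near $\mathcal L$ this is the condition $\sum m_j\tau_j=m\tau$, so Step 5 gives (c).

The length $m$ of a closed route is even. One more idle line adds $2(n-1)\equiv2\pmod4$ to it, so we may choose the parity of $l$ to make $m/2$ odd. Half of the visits are to odd levels, hence $\sum jm_j$ is odd. This proves (a).

Finally, $\lambda_i$ is twice the component of $\beta_\omega$ normal to the mirror of $R_1$, and $\beta_\omega$ is the vector of a translation that is a fixed word in the $R_j$. So $\lambda_i$ has the form stated in (b). The independence of the $\lambda_i$ under translations of lines is an open condition, so it holds for $\mathcal L$.
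\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S7}

Take the data of Lemma~\ref{main} and a transcendental number $c_0>1$. Let $\eta$ be given by Lemma~\ref{passage} for $c$ near $c_0$ and angles near $\tau$. Scaling $\mathcal L$, we may assume that $C<\eta$.

For integers $K_j\equiv1\pmod4$ put
\[
A=\sum m_jK_j,\qquad B=\sum m_j(jK_j-1).
\]
For the ladder \eqref{par}, the condition $\sum m_j\tau_j=m\tau$ is the equation of a line
\begin{equation}\label{line}
At+B\psi=r\pi,\qquad r=\frac{m\tau}\pi+\frac{A-m}2\in\Z_{>0}.
\end{equation}
Call a point $(t,\psi)$ of this line \emph{good} if Lemma~\ref{passage} applies to it and the ladder \eqref{par}, after a common shift of the centres and division by $\psi^2$, lies in a fixed small neighbourhood of $\mathcal L$. We take the neighbourhood so that Lemma~\ref{main}(c) holds and $\lambda\in\Lambda$ in it. Good points form an open subset of the line.

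\begin{Lm}\label{arith}
The $K_j$ can be chosen so that $A$ and $B$ are coprime, the line \eqref{line} has a good point, and the restrictions of $\lambda_1,\dots,\lambda_d$ to this line are linearly independent functions.
\end{Lm}

\begin{proof}
\emph{A good point.} If $\tau_j=\tau+\psi x_j$ with bounded $x_j$, Taylor expansion of \eqref{par} gives
\[
F_j=F_*+\psi^2\Bigl(\frac{(c+j)^2}2-\frac{c+j}2\cot\frac\tau2-\frac{x_j}{4\sin^2(\tau/2)}\Bigr)+O(\psi^3),
\]
where $F_*$ does not depend on $j$. Let $x_j^0$ be the value for which the bracket equals $F_j^0$ at $c=c_0$.

Put $v_0=4\,L!\,m\prod m_j$. Let $v$ be a large power of $v_0$, and choose $u\equiv1\pmod{v_0}$ with $c=u/v$ close to $c_0$. The numbers $u_j=u+jv$ are congruent to $1$ modulo $v_0$. They are pairwise coprime, because all prime factors of their differences divide $v_0$. Choose integers $k_j\equiv1\pmod4$ with $k_j/v$ close to $x_j^0$. We require also that, modulo every odd prime dividing $v_0$, $k_L\equiv1$ and $k_j\equiv0$ for $j<L$. By the Chinese remainder theorem there are arbitrarily large $Z$ with
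\[
Z\equiv0\pmod{v_0},\qquad Z\equiv-k_j\pmod{u_j}\quad(1\le j\le L).
\]
Put $K_j=(Z+k_j)/u_j$. Then $K_j\equiv k_j\pmod{v_0}$ and $K_j(c+j)=(Z+k_j)/v$. Let $\bar k=\sum m_jk_j/m$, and define
\[
\psi_0=\frac{\tau-\pi/2}{(Z+\bar k)/v-1},\qquad t_0=\frac\pi2+c\psi_0 .
\]
At this point $\tau_j=\tau+\psi_0(k_j-\bar k)/v$. So $(t_0,\psi_0)$ lies on the line \eqref{line}, and it is good if $v$ and then $Z$ are large.

\emph{Coprimality.} By Lemma~\ref{main}(a), $B$ is odd and $A\equiv1$ modulo every odd prime dividing $v_0$. So no prime factor of $v_0$ divides both. Put
\[
E=uA+vB=mZ+\sum m_jk_j-vm,\qquad U=\prod u_j .
\]
The allowed values of $Z$ form a progression with difference $v_0U$. Along it the pair $(A,E)$ increases by
\[
(A_1,E_1)=\Bigl(v_0\sum m_jU/u_j,\ mv_0U\Bigr),
\]
and every common prime factor of $A_1$ and $E_1$ divides $v_0$. The integer $\Delta=AE_1-EA_1$ is constant along the progression. It is an affine function of $k_L$ with coefficient $v_0U(m/u_L-\sum m_j/u_j)\ne0$. Replacing $k_L$ by $k_L+v_0$ if necessary, we may assume that $\Delta\ne0$.

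A common prime factor of $A$ and $B$ divides $E$ and $\Delta$, but not $v_0$. Each prime dividing $\Delta$ but not $v_0$ divides both $A$ and $E$ for at most one residue class of terms of the progression. Hence $\gcd(A,B)=1$ for arbitrarily large $Z$.

\emph{Independence.} The numbers $f_j=1/(c_0+j)$ are linearly independent over $\Q$. Put $\bar f=\sum m_jf_j/m$. Parametrize the line \eqref{line} by $t=t_0+\psi_0x$, $\psi=\psi_0(1-Ax/B)$. Let $v\to\infty$ and $Z/v\to\infty$. Then $K_j\psi_0\to(\tau-\pi/2)f_j$. Uniformly for small $|x|$,
\[
\tau_j\to\tau_j(x):=\tau+\alpha x(f_j-\bar f)
\]
with a constant $\alpha>0$. Also, by \eqref{par}, $F_j/\psi$ equals $\frac12\cot(\tau_j/2)+o(1)$ up to a term independent of $j$. So $\lambda_i/\psi$ tends to $\Lambda_i(\tau_1(x),\dots,\tau_L(x))$, where
\[
\Lambda_i(\tau_1,\dots,\tau_L)=\lambda_i\bigl(\tau_1,\dots,\tau_L;\ \tfrac12\cot\tfrac{\tau_1}2,\dots,\tfrac12\cot\tfrac{\tau_L}2\bigr).
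\]
It suffices to prove that these limit functions of $x$ are linearly independent.

Suppose that $\sum\rho_i\Lambda_i$, with real $\rho_i$, vanishes at the points $(\tau_j(x))$. After multiplication by $\prod\sin(\tau_j/2)$ it is a trigonometric polynomial in the $\tau_j/2$. An integer vector is orthogonal to $(f_j-\bar f)$ only if it is proportional to $(m_j)$. Thus two frequencies coincide on our segment only if they coincide on the hyperplane $\sum m_j\tau_j=m\tau$. So $\sum\rho_i\Lambda_i$ vanishes on this hyperplane.

Differentiate along the hyperplane at $\tau_1=\dots=\tau_L=\tau$. There all centres are equal, and for equal centres the $\lambda_i$ vanish whatever the angles. We obtain $\sum\rho_i\lambda_i(\tau,\dots,\tau;F)=0$ for all $F$ with $\sum m_jF_j=0$. The same holds for constant $F$, and hence for all $F$. By Lemma~\ref{main}(b), all $\rho_i=0$.
\end{proof}

Fix these $K_j$; they do not depend on $N$. Choose integers $A',B'$ with $AA'+BB'=1$ and write the line \eqref{line} as
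\[
t=r\pi A'+B\beta,\qquad \psi=r\pi B'-A\beta .
\]
The good points include a closed interval of values of $\beta$, say of length $\pi\varepsilon$. The number of integers $k$ coprime to $rM$ with $k\theta$ in this interval is at least $\varepsilon\phi(rM)/r-2^{\omega(rM)}$. Here $\phi$ is Euler's function and $\omega$ counts distinct prime factors. For large $N$ this bound is positive. Take such a $k$ and put $\beta=k\theta$. Then $t=a\theta$ and $\psi=q\theta$, where
\[
a=rMA'+Bk,\qquad q=rMB'-Ak,\qquad \gcd(a,q)=\gcd(rM,k)=1 .
\]

The ladder \eqref{par} contains an exchange $(\sigma,\lambda)$ with $\lambda\in\Lambda$. We check that its lengths are rationally independent. By \eqref{par} and Lemma~\ref{main}(b), on the line \eqref{line} the $\lambda_i$ are fixed rational functions of $y=e^{i\beta/2}$ over $\Q(i)$. They are linearly independent by Lemma~\ref{arith}. A rational relation between their values would therefore make $y$ a root of a nonzero polynomial over $\Q(i)$ of degree bounded independently of $N$. But $y$ is a root of unity whose order is divisible by $M$, so its degree over $\Q(i)$ is at least $\phi(M)/2$. For large $N$ this is impossible.

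It remains to transfer the exchange to the billiard. Outside countably many segments, every point $\xi$ of the parallelogram has a bi-infinite ladder orbit. Apply Lemmas~\ref{passage}, \ref{chart} and~\ref{lift} in turn, with a fixed large $\kappa$. We get a $\Phi$-orbit through a point $p_0=\Psi_\kappa(\xi)$, where $\Psi_\kappa$ is an invertible real-affine map.

On each of the $d$ pieces, the ladder route up to the return $\xi\mapsto\xi'$ is constant. So the sector angles $\varphi_0,\dots,\varphi_{j-1}$ up to this return are constant too. The return is a translation, hence $\sum\varphi_l\in2\pi\Z$, that is, $n_j\in2M\Z$. By Lemma~\ref{chart}(2) and Lemma~\ref{lift}, $p_{n_j}=\Psi_\kappa(\xi')$. By Lemma~\ref{chart}(3) and Lemma~\ref{lift}, the sequence of support vertices between $p_0$ and $p_{n_j}$ is the same on a dense subset of the piece. The points with a given finite sequence of support vertices form a convex set, so the sequence is the same on the whole open piece. Thus $\Phi$ contains the exchange $(\sigma,\lambda)$. \qed

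\section{Proofs of Theorems \ref{T1} and \ref{T2}}

Apply Theorem~\ref{T3} with $d=2$ and the transposition $\sigma$, and let $N_0$ be the resulting threshold. For $N\ge N_0$ the exchange is an irrational rotation. So a dense subset of its parallelogram has infinite orbits. Since periodic points form an open set, the parallelogram contains none of them. This proves Theorem~\ref{T1}.

The construction gives such a parallelogram $V_\kappa$ for every large $\kappa\in\Z+N/2$. By the formula for $p_0$ in Lemma~\ref{lift}, $V_{\kappa+1}=V_\kappa+(1-\zeta)/\mu$. By the same lemma, $\Phi^l(V_\kappa)=V_\kappa+l\zeta$ for $0\le l\le\kappa/2$. The vectors $(1-\zeta)/\mu$ and $\zeta$ generate a lattice. So the translates of one parallelogram by all vectors of this lattice in some open angle are free of periodic points. Their union has positive lower density. Boundary points have measure zero, and Theorem~\ref{T2} follows. \qed

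\end{document}
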